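\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\EE{\mathbb{E}}\def\FF{\mathbb{F}}
\def\OO{\mathbb{O}}\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}\def\s{\sigma}\def\ep{\epsilon}\def\ov{\overline}\def\bs{\backslash}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Isom}{Isom}
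\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\rk}{rk}
\def\Wh{\mathrm{Wh}}\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\SL{\mathrm{SL}}

\title[Kontsevich's rationality conjecture]{Kontsevich's rationality conjecture\\
and multiplication kernels\\ for local systems on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kontsevich's rationality conjecture for the Ruelle zeta functions of rank two
local systems on the projective line minus four points. On any curve and in higher rank,
we continue such zeta functions meromorphically, and we construct $\ell$-adic
multiplication kernels for all generic local monodromies, tame or wild.
\end{abstract}

\maketitle
\tableofcontents

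\section{Introduction}

\subsection{Main result}

Let $k=\FF_q$, let $k_m$ be its extension of degree $m$, and write $Q=q^m$.
Let $X$ be a smooth projective geometrically connected curve over $k$ of genus $g$.
A \emph{local system} will mean a lisse $\ov\QQ_\ell$-sheaf on a dense open subset
$j:\ov U\hookrightarrow\ov X=X\otimes\ov k$.

Let $\s$ be an irreducible local system fixed by the Frobenius $\Fr$ of $k_m$.
All Weil structures on $\s$ induce the same one on $\End\s$, so we may form the nonzero number
\[
J(\s)=\det\bigl(1-\Fr\mid H^1(\ov X,j_*\End\s)\bigr).
\]

Take first $X=\PP^1$ and four points $S=\{0,1,c,\infty\}\subset\PP^1(k)$.
Let $\Loc_m(S)$ be the set of irreducible rank two local systems on the complement of $S$
that are fixed by $\Fr$ and have nontrivial unipotent monodromy at each point of $S$.
Each has a unique Weil structure with determinant $\ov\QQ_\ell(-1)$ such that Frobenius acts by $-1$
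on the inertia invariants at $\infty$. Let $T_x(\s)$ be the trace of $\Fr$ on the stalk of $j_*\s$ at $x$. Set
\[
\Corr(m,r)=-\frac{(-1-Q)^r}{(1-Q^{-1})(1-Q^2)}.
\]

The following statement was conjectured by Kontsevich \cite[\S1.3.2, Conjecture 4]{K}
on the basis of computer experiments.

\begin{theorem}\label{thm:rat}
For $r\ge1$ and $x_1,\dots,x_r\in\PP^1(k)\setminus S$, the series
\[
\exp\Bigl(-\sum_{m\ge1}\frac{t^m}{m}\Bigl\{\sum_{\s\in\Loc_m(S)}
\frac{T_{x_1}(\s)\cdots T_{x_r}(\s)}{J(\s)}+\Corr(m,r)\Bigr\}\Bigr)
\]
is a rational function of $t$. It is an alternating product of Tate twists of zeta functions of
varieties over $k$. In particular, its zeros and poles are $q$-Weil numbers.
\end{theorem}

\begin{remark}
Our sign at $\infty$ is the one that gives the relation $\sum_{x\in k_m}T_x=1$ of \cite[\S0.1]{K}.
By the Lefschetz formula, $1/J(\s)$ is the eigenvalue of the operator
$(Q+1-T_{tan})^{-1}$ used there.
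\end{remark}

Now let $X$ be arbitrary, and let $D$ be an effective divisor on $X$.
Let $\Loc_m(D)$ be the finite set of irreducible local systems of rank $n$ and Artin conductor $D$
that are fixed by $\Fr$.

\begin{theorem}\label{thm:mero}
For $n\ge2$, $r\ge0$ and points $x_i,x_i'\in X(k)$ outside $D$, the series
\[
\exp\Bigl(-\sum_{m\ge1}\frac{t^m}{m}\sum_{\s\in\Loc_m(D)}\frac1{J(\s)}
\prod_{i=1}^r\tr(\Fr_{x_i}\mid\s)\tr(\Fr_{x'_i}\mid\s^\vee)\Bigr)
\]
extends to a meromorphic function on $\CC$.
\end{theorem}

Kontsevich also proposed \cite[\S2]{K} that such a sequence of finite sets is the spectrum of a single
commutative algebra whose structure constants are motivic functions.

Let $\cC$ be the following tensor category. We start with schemes of finite type over $k$, take as morphisms
$Y\to Y'$ the counting functions on $Y\times Y'$ (see Section~\ref{ss:mot}), compose them as matrices,
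and adjoin images of idempotents. It has fiber functors $\phi_m(Y)=\QQ^{Y(k_m)}$, on which $\ZZ/m$ acts.
Kontsevich's category maps to $\cC$ compatibly with these.
For a number field $\EE$, let $\cC_\EE$ be the variant whose morphisms are $\EE$-valued $\ell$-adic trace
functions, with the functions $Q^i-1$ inverted. Its fiber functors take values in $\EE$-vector spaces.

Let $S\subset X$ be finite and nonempty. Let $R=(R_s)$ be a Frobenius-stable collection of semisimple
$n$-dimensional representations of the inertia groups at the geometric points of $S$.
Let $\Loc_m(R)$ be the set of semisimple local systems on $\ov X\setminus\ov S$, fixed by $\Fr$, whose local
monodromy has semisimplification $R$. Call $R$ \emph{generic} if all members of all the sets $\Loc_m(R)$ are irreducible.
This holds if one $R_s$ is irreducible, or if $R$ is tame and in general position in the sense of \cite[2.10]{D2}.

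\begin{theorem}\label{thm:alg}
\begin{enumerate}
\item For generic $R$, there are a number field $\EE$ and a commutative associative unital algebra $A$ in $\cC_\EE$
such that every $\phi_m(A)$ is semisimple and
\[
\Hom_{\EE\text{-}\mathrm{alg}}(\phi_m(A),\CC)\simeq\Loc_m(R),
\]
equivariantly for $\Aut(\CC/\EE)\times\ZZ/m$.
\item For $q=3$, $X=\PP^1$, $n=1$ and $D=[0]+[1]+[\infty]$, no commutative unital algebra $A$ in $\cC$ admits
$\Aut(\CC)\times\ZZ/m$-equivariant bijections $\Hom_{\mathrm{alg}}(\phi_m(A),\CC)\simeq\Loc_m(D)$ for all $m$.
\end{enumerate}
\end{theorem}

Here $\Aut(\CC)$ acts on local systems by conjugating Frobenius traces.

\begin{remark}
Part (2) shows that the proposal fails with integer coefficients, so that some denominators must be allowed.
Part (1) does not settle the amended proposal in full. We do not treat nongeneric $R$ or varieties of higher dimension,
and we prove associativity as an identity of trace functions, not of motives.
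\end{remark}

\subsection{Sketch of proof}

The method comes from Nadler and Yun's proof \cite{NY} of the Geometric Langlands correspondence for rank one
groups on $\PP^1$ with three marked points. They act by Hecke operators on one Whittaker object, which corresponds to
the structure sheaf of the moduli of local systems, and they analyze separately what comes from lower level
and from Eisenstein series. We do this with functions, over all the fields $k_m$ at once.

\subsubsection{Whittaker function}
The Whittaker function $\Wh$ is supported on a substack of finite type of the moduli of bundles.
If $h$ is a Hecke operator given by an algebraic correspondence, then $\langle h\Wh,\Wh\rangle$ is essentially a difference of
two point counts. It is also the integral of the eigenvalue of $h$ against a positive measure on Langlands parameters,
and new forms have mass proportional to $1/J(\s)$ up to local factors.

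\subsubsection{Old forms}
On $\PP^1$ with four points, the rest of the measure comes from Eisenstein series of level one.
Their contribution is an elementary integral, which differs from $\Corr(m,r)$ by a Laurent polynomial in $Q$.
This gives Theorem~\ref{thm:rat}.

\subsubsection{New forms}
In general we do not compute the rest of the measure. We remove it with Hecke operators built from coefficients of $L$-functions.
The semisimplified local monodromy can be cut out exactly. Irreducibility can be cut out with an error $O(Q^{-N})$ for any $N$.
This uses that $\Wh$ sees only tempered parameters, and it suffices for Theorem~\ref{thm:mero}.
Finally, a Rankin--Selberg coefficient provides dual bases for the measure, and hence the structure constants in Theorem~\ref{thm:alg}.

\subsection{Motivations}

Drinfeld \cite{Dr} found that the number of rank two local systems fixed by $\Fr$ depends on $m$ as in a Lefschetz formula.
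Deligne \cite{D2} conjectured generalizations, and Yu proved them in the unramified case and in the tame regular generic case
\cite{Y1,Y2}. Kontsevich asked for a structure behind such formulas. If Frobenius were an algebraic self-map of a moduli space,
the sums in Theorems~\ref{thm:rat} and \ref{thm:mero} would be the local terms of an Atiyah--Bott formula.
The correction term would then account for missing fixed points.

For four points, Kontsevich wrote down the Hecke operators and their multiplication table, and uit de Bos \cite{U}
constructed the corresponding eigensheaves. Kontsevich and Odesskii \cite{KO} found further explicit multiplication kernels.
An approach to the algebras through functorial lifting is attributed in \cite{K} to V.~Lafforgue.
We know of no earlier proof of Theorem~\ref{thm:rat}, and of no construction of the algebras for arbitrary genus and rank.

Several of our tools are classical. Computing $\langle h\Wh,\Wh\rangle$ in two ways is the Petersson--Kuznetsov formula,
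and we handle old vectors as in \cite{ILS}. Norms of cusp forms are computed by the method of \cite{JS}, whose geometric form
is due to Lysenko \cite{Ly}. Removing the harmonic weight by Hecke polynomials goes back to \cite{KM}.
The reading of such pairings as fixed point formulas on the moduli of local systems is developed in \cite{BSV}.

\subsection{Conventions}

We fix a prime $\ell\nmid q$ and an isomorphism $\ov\QQ_\ell\simeq\CC$, to which all weights refer. Frobenius is geometric.
We write $X_m=X\otimes k_m$, and $F$, $\AA$, $\OO$ for its function field, adeles and integral adeles.
The residue field at a place $v$ has $Q_v$ elements. Implied constants are independent of $m$ and $\s$.

\section{General constructions}

This section fixes the classes of functions and operators used throughout.

\subsection{Motivic functions}\label{ss:mot}

A \emph{function} on a scheme $Y$ of finite type over $k$ is a sequence of maps $f_m:Y(k_m)\to\CC$.
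A \emph{trace function} is a $\ZZ[Q^{\pm1}]$-linear combination of functions
\[
y\longmapsto\sum_{z\in Z_y(k_m)}\tr(\Fr_z\mid\cF),
\]
where $Z\to Y$ is of finite type and $\cF$ is lisse on $Z$. It is a \emph{counting function} if all the sheaves $\cF$ are trivial.
Both classes are stable under sums, products, pullback and summation along fibers.
By the theorems of Grothendieck and Deligne, a counting function on a point has the form $\sum_i\pm\alpha_i^m$,
where the $\alpha_i$ are $q$-Weil numbers.

\subsection{Weights}\label{ss:wt}

Fix $n$ and $D$. Let $V$ be the complement of $D$, and fix a dense affine open $U\subset V$.
Let $\Omega_m$ be the set of semisimple lisse Weil sheaves on $V_m$ of rank $n$, pure of weight $0$, and of conductor at most $D$.
The circle acts on $\Omega_m$ by constant twists. By Lafforgue \cite[VII.6]{L}, the elements of $\Loc_m(D)$ correspond to
the orbits of those $\s$ that are geometrically irreducible of conductor exactly $D$.

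Let $\cG$ be a lisse Weil sheaf on $U_m$, pure of weight $0$. We will use the following facts,
for which see \cite[1.4, 1.8.4, 3.2.3]{D1}. First,
\[
L(U,\cG,T)=\frac{\det(1-T\Fr\mid H^1_c(\ov U,\cG))}{\det(1-T\Fr\mid H^2_c(\ov U,\cG))},
\]
where $H^2_c(1)$ is the space of geometric coinvariants and is pure of weight $0$.
We write $c_d(\cG)$ for the coefficient of $T^d$. Second, there is an exact sequence
\begin{equation}\label{eq:seq}
0\to H^0(\ov U,\cG)\to\bigoplus_{s\in\ov X\setminus\ov U}\cG^{I_s}\to H^1_c(\ov U,\cG)\to H^1(\ov X,j_*\cG)\to0.
\end{equation}
The last term is pure of weight $1$. A unipotent Jordan block of size $i$ at $s$ contributes one eigenvalue of weight $1-i$ to $\cG^{I_s}$.
Third, if $H^0=H^2_c=0$, the Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{eq:gos}
\dim H^1(\ov X,j_*\cG)=(2g-2)\rk\cG+\deg(\text{conductor of }\cG).
\end{equation}
All sheaves below have bounded rank and slopes, so their Betti numbers are bounded independently of $m$.

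\subsection{Hecke modifications}

Let $G=\GL_n$, and give $G(\OO)$ volume $1$. Let $K=K_1(D)\subset G(\OO)$ be the subgroup of matrices whose last row is
$e_n=(0,\dots,0,1)$ modulo $D$. To $\gamma\in G(\AA)$ we attach the bundle $\cE$ whose local sections are the rows
$\xi\in F^n$ with $\xi\gamma$ integral. Then $G(F)\bs G(\AA)/K$ classifies bundles with a nowhere vanishing section over $D$,
and the point $\cE$ has measure $\vol(K)/\#\Aut\cE$.

For an effective divisor $E=\sum e_xx$ on $V_m$ and $\s\in\Omega_m$, put
\[
a_E(\s)=\prod_x\tr(\Fr_x\mid\Sym^{e_x}\s).
\]
Summing over the upper, respectively lower, modifications that change the determinant by $E$ defines two Hecke operators.
On a form with parameter $\s$, they act by $Q^{(n-1)\deg E/2}$ times $a_E(\s)$, respectively $a_E(\s^\vee)=\ov{a_E(\s)}$.
Twisting bundles by a divisor $\fa$ on $V$ acts by $\det\s(\fa)$.

\begin{defn}
A \emph{Hecke family} on $Y$ is a family of functions $h_y$ on $\Omega_m$, for $y\in Y(k_m)$ and $m\ge1$,
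that is a finite sum of expressions
\[
\sum_{z\in Z_y(k_m)}f(z)\,\det\s(\fa)\prod_ia_{E_i(z)}(\s)\prod_ja_{E'_j(z)}(\s^\vee).
\]
Here $Z\to Y$ is of finite type, $f$ is a counting function on $Z$, the maps $E_i,E'_j$ are morphisms from $Z$ to symmetric powers of $V$, and
\[
n\deg\fa+\sum\deg E_i=\sum\deg E'_j.
\]
If $f$ is allowed to be a trace function, we call the family \emph{twisted}. If $Y$ is a point, we speak of a \emph{Hecke function}.
\end{defn}

The condition on degrees makes $h_y$ invariant under constant twists. It also ensures that $h_y$ is the eigenvalue of a
degree-preserving Hecke operator whose normalization involves only integral powers of $Q$. We denote this operator by $h_y$ as well.
Hecke families are stable under products and summation along fibers. An untwisted family is bounded by a power of $Q$.

\begin{lemma}\label{l:euler}
Let $\tau$ be a lisse sheaf on $U$. Then $c_d(\s\otimes\s'^\vee\otimes\tau)$ is a finite sum, independent of $m$, of expressions
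\[
\sum_{z\in Z(k_m)}f(z)\prod_ia_{E_i(z)}(\s)\prod_ja_{E'_j(z)}(\s'^\vee),\qquad \sum\deg E_i=\sum\deg E'_j=d.
\]
Here $f$ is a trace function, and it is a counting function if $\tau$ is trivial.
The same holds with $\s$ or $\s'$ omitted.
\end{lemma}

\begin{proof}
The Euler factor at $x$ is a universal series in $t=T^{\deg x}$ with constant term $1$.
Its coefficient of $t^b$ is an integer polynomial in the traces of $\Fr_x$ on symmetric powers of $\s$, $\s'^\vee$ and $\tau$,
of weighted degree $b$ in each of the three. Working modulo successive powers of $t$, we write it as
$\prod_M(1+Mt^{b(M)})^{n_M}$. The product runs over monomials $M$ of this kind, finitely many in each degree $b(M)$, and $n_M\in\ZZ$.

The coefficients of a product of series with constant term $1$, or of the inverse of one, are integer polynomials in the given coefficients.
So it is enough to consider
\[
\prod_x\bigl(1+M_xT^{b\deg x}\bigr)=\sum_{E\text{ reduced}}T^{b\deg E}\prod_{x\in E}M_x .
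\]
The last product is a product of terms $a_{iE}(\s)$, $a_{iE}(\s'^\vee)$ and $a_{iE}(\tau)$.
On the scheme of reduced divisors of degree $e$, the function $E\mapsto a_{iE}(\tau)$ is the trace function of the descent of
$(\Sym^i\tau)^{\boxtimes e}$.
\end{proof}

Suppose $\tau$ is pure of weight $0$. The lemma shows that $c_d(\End\s\otimes\tau)$ and
\[
|c_d(\s\otimes\tau)|^2=c_d(\s\otimes\tau)\,c_d(\s^\vee\otimes\tau^\vee)
\]
are twisted Hecke functions. They are untwisted if $\tau$ is trivial.

\subsection{Whittaker function}

Fix a nonzero rational differential on $X$, and an idele $\delta$ of $X$ with the same divisor.
Together with a nontrivial character of the prime field, the residue pairing gives a character $\psi$ of $\AA/F$.
Let $N\subset G$ be the upper unipotent subgroup, and extend $\psi$ to $N(\AA)$ by summing the entries just above the diagonal.
Put $\gamma_0=\diag(\delta^{1-n},\dots,\delta^{-1},1)$. The associated bundle has degree $d_0=-n(n-1)(g-1)$.

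\begin{defn}
The \emph{Whittaker function} $\Wh$ is the finitely supported function on $G(F)\bs G(\AA)/K$ such that, for every function $f$ on this set,
\[
\langle f,\Wh\rangle=\int_{N(F)\bs N(\AA)}f(\nu\gamma_0)\,\ov{\psi(\nu)}\,d\nu .
\]
Here $d\nu$ is the invariant probability measure.
\end{defn}

For $a\in k_m^\times$, the matrix $\diag(a^{n-1},\dots,a,1)$ lies in $G(F)\cap K$ and commutes with $\gamma_0$.
Conjugating by it shows that $\Wh$ does not change when $\psi$ is replaced by $\psi(a\,\cdot)$.
This reflects the $\mathbb G_m$-equivariance used to define the Whittaker sheaf in \cite[\S2.5]{NY}.

\section{Automorphic side}

We compute $\langle h\Wh,\Wh\rangle$ first from the definition, and then from the spectral decomposition.

\subsection{Counting modifications}

\begin{prop}\label{p:count}
If $h$ is a Hecke family on $Y$, then $y\mapsto\vol(K)\langle h_y\Wh,\Wh\rangle$ is a counting function.
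If $h$ is twisted, it is a trace function.
\end{prop}

\begin{proof}
Choose an idele $\beta$ of $X$ whose divisor is at least that of $\delta$ and has large degree.
Let $N_0\subset N(\AA)$ consist of the matrices with $(i,j)$ entry in $\beta^{i-j}\OO$, and let $N_1=\gamma_0N(\OO)\gamma_0^{-1}$.
By the vanishing of $H^1$ for line bundles of large degree, $N(\AA)=N(F)N_0$ for all $m$.

Choose complements to $\delta^{i-j}\OO$ in $\beta^{i-j}\OO$ that are defined over $k$. The matrices with entries in these
complements form an affine space $B$, and $B(k_m)$ is a set of representatives for $N_0/N_1$.
We obtain an algebraic family $\cE_b$ of bundles with level structure, attached to $b\gamma_0$, and a regular function $l$ on $B$.
Writing $\psi_m$ for the resulting character of $k_m$, we have
\[
\Wh(\cE)=\vol(K)^{-1}Q^{-\dim B}\sum_{b\in B(k_m)}\#\Isom(\cE,\cE_b)\,\psi_m(l(b)).
\]

It suffices to treat a composite $h_y$ of modifications and a twist. Let $C\to Y$ classify points $b,b'\in B$,
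a chain of modifications of the given type starting at $\cE_b$, and an isomorphism from its twisted last term to $\cE_{b'}$.
This is a scheme of finite type, built from Quot and Isom schemes. Put $l_C=l(b')-l(b)$. Then
\begin{equation}\label{eq:geom}
\vol(K)\langle h_y\Wh,\Wh\rangle=Q^{-2\dim B}\sum_{C_y(k_m)}\psi_m(l_C).
\end{equation}
The left side is the same for all nontrivial characters $\psi_m$. By Fourier inversion, all nonzero values of $l_C$ are taken
equally often on $C_y(k_m)$. Hence the sum equals $\#\{l_C=0\}-\#\{l_C=1\}$.
\end{proof}

\subsection{New forms}

For geometrically irreducible $\s\in\Omega_m$, put
\[
L^*(\s)=\det\bigl(1-Q^{-1}\Fr\mid H^1_c(\ov U,\End\s)\bigr),\qquad
Z(\s)=\prod_{v\notin U}\prod_{i,j}\frac1{1-\alpha_{v,i}\ov\alpha_{v,j}Q_v^{-1}}.
\]
Here the $\alpha_{v,i}$ are the eigenvalues of $\Fr_v$ on $\s^{I_v}$.
By Section~\ref{ss:wt}, we have $L^*(\s)\ne0$ and $|\alpha_{v,i}|\le1$. In particular $Z(\s)=1+O(Q^{-1})$.

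\begin{prop}\label{p:mass}
There is a finite positive measure $\mu_m$ on $\Omega_m$ such that $\langle h\Wh,\Wh\rangle=\int h\,d\mu_m$
for every Hecke operator $h$ on $V_m$. The orbit attached to $\s\in\Loc_m(D)$ has mass $\mu(\s)$ given by
\[
\vol(K)\mu(\s)=\frac{Q^{-\kappa}}{L^*(\s)Z(\s)},\qquad
\kappa=n\deg D+(g-1)\Bigl(n^2-\sum_{i<j}(2j-2i-1)\Bigr).
\]
\end{prop}

\begin{proof}
By \cite{MW2}, the space $L^2(G(F)\bs G(\AA))$ is an integral of representations unitarily induced from the discrete spectrum of Levi subgroups.
By \cite{MW1}, a discrete representation of a general linear group that is not cuspidal is not generic.
Therefore $\Wh$ pairs trivially with all constituents except those induced from unitary cuspidal representations.
By \cite[VI.9, VII.5, VII.6]{L}, these have semisimple parameters that are pure of weight $0$, with the same local $L$-factors and conductors.
A generic representation has a $K$-fixed vector exactly when its conductor is at most $D$, and the vector is unique up to scalars
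when equality holds \cite{JPSS,Ma}. This gives $\mu_m$.

Let $\varphi$ be the new form attached to $\s\in\Loc_m(D)$, and let $W$ be its Whittaker function, normalized by $W(\gamma_0)=1$.
Let $G^d\subset G(\AA)$ be the locus of bundles of degree $d$, and let $\|\varphi\|_d^2$ be the integral of $|\varphi|^2$ over $G(F)\bs G^d$.
This depends only on $d$ modulo $n$. Since $\Wh$ is supported in degree $d_0$, multiplicity one gives $\mu(\s)=1/\|\varphi\|^2_{d_0}$.

Let $\Phi$ be the characteristic function of the rows in $\OO^n$ that are congruent to $e_n$ modulo $D$.
Put $\theta(\gamma)=\sum_{\xi\in F^n\setminus0}\Phi(\xi\gamma)$. The support of $\varphi$ is compact modulo the center.
So for large $d$, Riemann--Roch gives $\theta=Q^{d+n(1-g-\deg D)}+O(1)$ on the part of this support in degree $d$.
The Rankin--Selberg unfolding \cite{JS} gives
\begin{equation}\label{eq:unfold}
\int_{G(F)\bs G^d}|\varphi|^2\theta=\int_{N(\AA)\bs G^d}|W(\gamma)|^2\Phi(e_n\gamma)\,d\gamma .
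\end{equation}

Substitute $\gamma=\gamma_0\gamma'$, so that the local additive characters have conductor zero.
At a place $v$, the integrand is supported on double cosets $N\varpi^\lambda K_v$ with $\lambda$ a partition, and $\lambda_n=0$ if $v\in D$.
Let $\delta_B$ be the modulus character. Such a double coset has volume $\delta_B^{-1}(\varpi^\lambda)$ times that of $NK_v$.
The local new vector takes the value $\delta_B^{1/2}(\varpi^\lambda)s_\lambda(\alpha_v)$ at $\varpi^\lambda$, where $s_\lambda$ is the Schur polynomial.
This is Shintani's formula for $v\notin D$, and the main result of \cite{Ma} for $v\in D$.
Finally, $N_1$ has volume $Q^\chi$ with $\chi=(g-1)\sum_{i<j}(2j-2i-1)$.

By Cauchy's identity, the right side of \eqref{eq:unfold} is therefore $Q^{-\chi}\vol(K)$ times the coefficient of $T^{d-d_0}$ in
\[
L(U,\End\s,T)\prod_{v\notin U}\prod_{i,j}\bigl(1-\alpha_{v,i}\ov\alpha_{v,j}T^{\deg v}\bigr)^{-1}.
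\]
The only pole of this function in $|T|<1$ is a simple pole at $Q^{-1}$. So the coefficient is asymptotic to $Q^{d-d_0}L^*(\s)Z(\s)$.
Now let $d\to\infty$ with $d\equiv d_0$ modulo $n$.
\end{proof}

\subsection{Old forms: $\PP^1$, 4 ramification points}

Return to the setting of Theorem~\ref{thm:rat}, and write $u=Q^{-1}$.
Let $d\zeta$ denote the invariant probability measure on the unit circle. Define
\begin{equation}\label{eq:eis}
\Eis_{2i}=\frac{u(1-u)(1+u)^4}{2}\int\bigl(Q|1+\zeta|^2\bigr)^i\frac{|1-\zeta|^2}{|1-u\zeta|^6}\,d\zeta,
\qquad \Eis_{2i-1}=-\frac{\Eis_{2i}}{Q+1}.
\end{equation}

\begin{prop}\label{p:four}
The function
\[
m\longmapsto\sum_{\s\in\Loc_m(S)}\frac{T_{x_1}(\s)\cdots T_{x_r}(\s)}{J(\s)}+\Eis_r
\]
is a counting function.
\end{prop}

\begin{proof}
Take $n=2$, and define $\Wh$ using the larger group $K_0(S)$ of matrices that are upper triangular modulo $S$.
The level structure is now a line in each fiber over $S$. We identify bundles that differ by a twist by $\cO(1)$.
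Thus we are working on $\PGL_2$, with a rescaled Haar measure, and $\Wh$ is supported on the even component.

Let $w$ be the Atkin--Lehner involution at $\infty$, given by the matrix
$\bigl(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\bigr)$.
Let $T_x$ also denote the sum over upper modifications at $x$. The operator $h=T_{x_1}\cdots T_{x_r}w^r$ preserves the components.
We will compute
\[
I=\frac{\langle h\Wh,\Wh\rangle}{(1-u)(Q+1)^4}.
\]

\emph{Counting.} The proof of Proposition~\ref{p:count} applies, since $w$ is the elementary modification along the line at $\infty$.
We have $\vol(K_0(S))=(Q+1)^{-4}$. Scalars now act freely on the isomorphisms classified by $C$, and they preserve $l_C$.
Replacing $C$ by its projectivization removes a factor $Q-1$ from \eqref{eq:geom}. Hence $I$ is a counting function.

\emph{Cusp forms.} The parameter of a cusp form of this level has unipotent local monodromy.
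It is geometrically irreducible, since otherwise it would be geometrically trivial and hence reducible.
By \eqref{eq:gos}, it is ramified at all four points. So cuspidal eigenforms, up to the constant quadratic twist, correspond to $\Loc_m(S)$.

Normalize the parameter to have determinant $\ov\QQ_\ell(-1)$. If Frobenius acts by $a_\infty=\pm1$ on its invariants at $\infty$,
then $w$ acts on the Steinberg new vector by $-a_\infty$. Thus $h$ acts by $\prod_iT_{x_i}(\s)$ on both twists.

To find the mass, apply Proposition~\ref{p:mass} with $D=S$ and $U=V$. We have
\[
\kappa=5,\qquad \vol(K_1(S))=u^8(1-u^2)^{-4},\qquad Z(\s)=(1-u^2)^{-4}.
\]
Frobenius has eigenvalues $1$ and $u$ on each $(\End\s)^{I_s}$. The space $H^1(\PP^1,j_*\End\s)$ has dimension $2$,
and Frobenius has determinant $Q$ on it. So \eqref{eq:seq} gives $L^*(\s)=uJ(\s)(1-u)^3(1-u^2)^4$. Altogether
\[
\mu(\s)=(1-u)(Q+1)^4/J(\s).
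\]
Hence cusp forms contribute the displayed sum to $I$. One-dimensional representations contribute nothing.

\emph{Eisenstein series of level one.} The continuous spectrum consists of the principal series $\pi(z)$ induced from
the characters $z^{\deg}$ with $|z|=1$. On $\pi(z)$, each $T_{x_i}$ acts by $a=Q^{1/2}(z+z^{-1})$.
Put $\zeta=z^2$, so that $a^2=Q|1+\zeta|^2$.

The Whittaker coefficient of the spherical Eisenstein series is a monomial in $z$ divided by the zeta function of $\PP^1$ at $T=u\zeta$.
The Plancherel measure is uniform in $z$. So the Whittaker function of level one has spectral density $C_0|1-\zeta|^2|1-u\zeta|^2$
for some constant $C_0$. This has total mass $2C_0(1+u+u^2)$.

On the other hand, the Whittaker functional of level one averages over extensions of $\cO(2)$ by $\cO$. It is
\[
f\longmapsto u\bigl(f(\cO\oplus\cO(2))-f(\cO(1)^2)\bigr).
\]
Its squared norm is
\[
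u^2\bigl((Q-1)^2Q^3+\#\GL_2(k_m)\bigr)=Q^3(1-u)^2(1+u+u^2).
\]
There are no cusp forms of level one, and so $C_0=Q^3(1-u)^2/2$.

\emph{Raising the level.} The Whittaker functional on $\pi(z)$ is a product of local functionals.
At a point of $S$, the Iwahori-fixed vectors are spanned by a spherical unit vector $v$ and its Atkin--Lehner translate $v'$.
The local functional vanishes on $v'$, and $\langle v,v'\rangle=\rho$ with $\rho=a/(Q+1)$.
Normalize the functional to be $1$ on $v$. It is then represented by $\xi=(v-\rho v')/(1-\rho^2)$, and
\[
\langle\xi,\xi\rangle=\frac1{1-\rho^2}=\frac{(1+u)^2}{|1-u\zeta|^2}.
\]
At $\infty$ we also have $\langle w\xi,\xi\rangle=-\rho\langle\xi,\xi\rangle$.

Thus passing to level $S$ multiplies the density by $(1+u)^8|1-u\zeta|^{-8}$. The operator $h$ inserts the factor $a^r$ if $r$ is even,
and $-a^{r+1}/(Q+1)$ if $r$ is odd. Dividing by $(1-u)(Q+1)^4$, we find that the continuous spectrum contributes $\Eis_r$ to $I$.
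\end{proof}

\begin{remark}
The normalizations can be checked at $r=0$. Take $B$ to be the line of extension classes.
Up to scalars, there is one isomorphism between any two nonsplit extensions with their lines, and the split extension has $Q-1$ automorphisms.
Hence $I=1$. Also $\Eis_0=u(1-u+u^2)/((1-u)^2(1+u))$. It follows that
\[
\sum_\s\frac1{J(\s)}=\frac{Q^2(Q-2)}{(Q-1)^2(Q+1)},
\]
which is the value found numerically in \cite[\S1.3.2]{K}.
\end{remark}

\section{Spectral side}

Now $X$, $n$ and $D$ are again arbitrary. We describe several subsets of $\Omega_m$ and $\Omega_m\times\Omega_m$ by Hecke functions.

\subsection{The diagonal}

\begin{lemma}\label{l:diag}
There are a scheme $Y$ and Hecke families $h,h'$ on $Y$ such that, for all $m$ and all $\s,\s'\in\Loc_m(D)$,
\[
\sum_{y\in Y(k_m)}h_y(\s)h'_y(\s')=\begin{cases}L^*(\s)&\text{if }\s=\s',\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}

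\begin{proof}
Choose a divisor $\fa$ on $V$ such that $d=n\deg\fa$ exceeds all the numbers $\dim H^1_c(\ov U,\s\otimes\s'^\vee)$.
If $\s\ne\s'$, then $L(U,\s\otimes\s'^\vee,T)$ is a polynomial of degree less than $d$, so $c_d=0$.
If $\s=\s'$, it is such a polynomial divided by $1-QT$, so $c_d=Q^dL^*(\s)$. By Lemma~\ref{l:euler}, the function
\[
Q^{-d}\,c_d(\s\otimes\s'^\vee)\,\det\s(-\fa)\det\s'(\fa)
\]
has the required form. Here $Y$ is the disjoint union of the schemes $Z$ occurring in that lemma.
\end{proof}

\subsection{Local monodromy}

Let $R$ be as in the introduction, and suppose that $D$ has support $S$.
Let $\ep_R$ be the characteristic function of those $\s\in\Omega_m$ whose local monodromy has semisimplification $R$.
Call a function on the sets $\Omega_m$ \emph{exact} if it is a twisted Hecke function divided by a product of factors $Q^i-1$.

\begin{prop}\label{p:exact}
If some $\Loc_{m_0}(R)$ has an irreducible member, then $\ep_R$ is exact.
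All the sheaves used to express it have their Frobenius traces in one number field $\EE$.
\end{prop}

\begin{proof}
For a representation $M$ of an inertia group, let $\mathbf a(M)$ be the Artin conductor of its semisimplification.
Suppose $M$ and $M'$ have the same dimension and factor through a finite quotient with lower ramification groups $\Gamma_i$.
Apply the definition of the conductor to the virtual representation $(M-M')\otimes(M-M')^\vee$, which has dimension $0$. We obtain
\[
2\mathbf a(M\otimes M'^\vee)-\mathbf a(\End M)-\mathbf a(\End M')
=\sum_{i\ge0}\frac{\langle M-M',M-M'\rangle_{\Gamma_i}}{[\Gamma_0:\Gamma_i]}.
\]
The right side is nonnegative, and it vanishes only if $M\simeq M'$.
By Grothendieck's monodromy theorem, this applies to our semisimplified local monodromies.

Give the irreducible member of $\Loc_{m_0}(R)$ a Weil structure whose determinant has finite order.
Let $\tau$ be its direct image from $V_{m_0}$ to $V$. By \cite[VII.6]{L}, the sheaf $\tau$ is pure of weight $0$ and has traces in a number field.
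Its local monodromy has semisimplification $R^{\oplus m_0}$. Write $\mathbf a_S$ for the sum of $\mathbf a$ over the geometric points of $S$.
Summing the displayed identity, we see that $\ep_R(\s)=1$ if and only if
\[
\mathbf a_S(\End\s)=\mathbf a_S(\End R)\quad\text{and}\quad \mathbf a_S(\s\otimes\tau^\vee)=m_0\,\mathbf a_S(\End R).
\]
It remains to show, for $\cG=\End\s$ and for $\cG=\s\otimes\tau^\vee$, that the level sets of $\mathbf a_S(\cG)$ have exact characteristic functions.

Choose a closed point $x_0\in V$, and an Artin--Schreier sheaf $\eta$ on $X\setminus x_0$ that is ramified at $x_0$.
In this proof we take $U=V\setminus x_0$. The sheaf $\cG\otimes\eta$ has no invariants or coinvariants under the inertia at $x_0$.
So its $L$-function is a polynomial of bounded degree $b(\s)$.

The leading coefficient has squared absolute value $Q^{\omega(\s)}$, where $\omega(\s)$ is the sum of the weights of $H^1_c$.
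A unipotent block of size $i$ raises the conductor above that of the semisimplification by $i-1$.
It also contributes the weight $1-i$ in \eqref{eq:seq}. These effects cancel, so \eqref{eq:gos} gives
\[
\omega(\s)=\mathbf a_S(\cG)+\text{constant}.
\]

We argue by descending induction on $d$. Suppose the characteristic function $\ep_d$ of $\{b\le d\}$ is exact, as it is for large $d$.
The exact function $\ep_d|c_d(\cG\otimes\eta)|^2$ equals $Q^{\omega(\s)}$ where $b=d$, and vanishes elsewhere.
The integers $\omega(\s)$ lie in a finite set independent of $m$. By Lagrange interpolation, the characteristic function of each set
$\{b=d,\ \omega=\omega_0\}$ is a polynomial in this function, with coefficients in $\ZZ[Q^{\pm1},(Q^i-1)^{-1}]$.
So all of these are exact, and so is $\ep_{d-1}$. Summing over $d$ finishes the proof.
\end{proof}

\subsection{Irreducibility and tangent spaces}

Let $\cH$ be the ring generated by $Q^{\pm1/2}$ and the untwisted Hecke functions.

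\begin{defn}
A function $f$ on the sets $\Omega_m$ is \emph{approximable} if for every $N$ there is $h\in\cH$ with
$\sup_{\Omega_m}|f-h|=O(Q^{-N})$.
\end{defn}

Approximable functions form a ring, which is closed under approximation in the same sense.
We call a subset approximable if its characteristic function is. We call a function on such a subset approximable if its extension by zero is.
We will use two closure properties.
\begin{enumerate}
\item[(a)] If a nowhere vanishing approximable function on an approximable subset is $1+O(Q^{-1/2})$, then its inverse is approximable.
This follows from the geometric series.
\item[(b)] If the characteristic function of a subset is within $O(Q^{-1/2})$ of an approximable function, then the subset is approximable.
Indeed, applying $x\mapsto3x^2-2x^3$ squares the error, up to a constant.
\end{enumerate}

\begin{lemma}\label{l:deg}
For $\s$ in an approximable subset, let $P_\s=\sum p_d(\s)T^d$ be a series such that each $|p_d|^2$ is approximable.
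Suppose that $P_\s$ is, coefficient by coefficient, within $O(Q^{-1/2})$ of a polynomial of bounded degree $b(\s)$
with constant term $1$ and all roots on the unit circle. Then the level sets of $b$ are approximable.
\end{lemma}

\begin{proof}
On $\{b\le d\}$, the function $|p_d|^2$ is within $O(Q^{-1/2})$ of the characteristic function of $\{b=d\}$.
Now use (b) and descending induction on $d$.
\end{proof}

\begin{prop}\label{p:approx}
Let $n\ge2$. The subset of $\Omega_m$ corresponding to $\Loc_m(D)$ is approximable.
So are the functions $L^*$, $1/J$ and $Z$ on it.
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:deg} on all of $\Omega_m$ to $L(U,\End\s,T/Q)^{-1}$. By Section~\ref{ss:wt}, this series is close to
$\det(1-T\Fr\mid H^2_c(1))$. The degree $b(\s)$ is the dimension of the space of geometric endomorphisms of $\s$.
Since $\s$ is geometrically semisimple, the level set $b=1$ is the geometrically irreducible locus.

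On this locus, apply the lemma to $L(U,\s,T/Q^{1/2})$. Since $n\ge2$, there is no $H^2_c$, and $b(\s)=\dim H^1(\ov X,j_*\s)$.
By \eqref{eq:gos}, the locus where the conductor equals $D$ is a level set of $b$.
This proves the first assertion. Let $\ep$ be the characteristic function of this locus.

On it, consider the polynomial of bounded degree
\[
P(T)=(1-Q^{1/2}T)\,L(U,\End\s,T/Q^{1/2})=\det(1-TQ^{-1/2}\Fr\mid H^1_c).
\]
Its coefficients are real and approximable. Hence $L^*=P(Q^{-1/2})$ is approximable.

Write $P=P_1P_0$, where $P_1$ comes from $H^1(\ov X,j_*\End\s)$ and $P_0=1+O(Q^{-1/2})$.
By Lemma~\ref{l:deg}, we may restrict to the locus where $P_1$ has a given degree $b$.
The trace form makes $H^1(\ov X,j_*\End\s)$ symplectic, with Frobenius a similitude of factor $Q$. So $P_1$ is monic.

Suppose $P'$ is monic of degree $b$ with approximable coefficients, and $P'=P_1+O(Q^{-N/2})$.
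For $N=1$, we can take $T^b$ plus the terms of $P$ of degree less than $b$.
The remainder of $P$ on division by $P'$ has approximable coefficients. It equals the remainder of $(P_1-P')P_0$, which is
\[
P_1-P'+O(Q^{-(N+1)/2}).
\]
Adding this remainder to $P'$ therefore replaces $N$ by $N+1$. So $P_1$ has approximable coefficients. Since
\[
J=P_1(Q^{1/2})=Q^{b/2}(1+O(Q^{-1/2})),
\]
property (a) shows that $1/J$ is approximable.

Finally, Proposition~\ref{p:mass} and Lemma~\ref{l:diag} give, for $\s\in\Loc_m(D)$,
\[
Z(\s)^{-1}=Q^\kappa\sum_{y\in Y(k_m)}\Bigl(\vol(K)\int\ep\,h_y\,d\mu_m\Bigr)h'_y(\s).
\]
Replace $\ep$ by an element of $\cH$ within $O(Q^{-N})$ of it. By Proposition~\ref{p:count}, the right side becomes an element of $\cH$.
The quantities $h_y$, $h'_y$, $\#Y(k_m)$ and $\vol(K)\mu_m(\Omega_m)$ are all bounded by a fixed power of $Q$.
So the error is $O(Q^{C-N})$, with $C$ independent of $N$. Thus $Z^{-1}$ is approximable, and by (a) so is $Z$.
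\end{proof}

\section{Kontsevich's conjectures}

We now compare the two sides to prove the theorems of the introduction.

\subsection{Rationality}

\begin{lemma}\label{l:corr}
For $r\ge1$, we have $\Eis_r-\Corr(m,r)\in\ZZ[Q^{\pm1}]$.
\end{lemma}

\begin{proof}
Put $\Delta=|1-u\zeta|^2$, and let $d\mu_{ST}=\frac12|1-\zeta^2|^2d\zeta$ be the Sato--Tate measure.
Since $Q|1+\zeta|^2=(Q+1)^2-Q^2\Delta$, formula \eqref{eq:eis} becomes, for $i\ge1$,
\[
\Eis_{2i}=(1-u)(1+u)^4\int\bigl((Q+1)^2-Q^2\Delta\bigr)^{i-1}\Delta^{-3}\,d\mu_{ST}.
\]
For $e\ge1$, the integral of $\Delta^{-e}$ is the Hilbert series of the $\SL_2$-invariants of $e$ vectors in the plane.
For $e=1,2,3$, the invariants are freely generated by the determinants of pairs. So the integral equals
\[
1,\qquad(1-u^2)^{-1},\qquad(1-u^2)^{-3}
\]
respectively. For $e\le0$, it lies in $\ZZ[u]$.

Expand the integrand by the binomial theorem. The term in $\Delta^{-3}$ contributes
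\[
(Q+1)^{2i-2}\frac{1+u}{(1-u)^2}=\frac{Q(Q+1)^{2i-1}}{(Q-1)^2}=\Corr(m,2i).
\]
Every other term contributes an element of $(Q+1)^3\ZZ[Q^{\pm1}]$. This proves the lemma for even $r$.
Dividing by $-(Q+1)$ proves it for odd $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
By Proposition~\ref{p:four} and Lemma~\ref{l:corr}, the expression in braces is a counting function.
That is, it is a finite sum of terms $\pm Q^i\,\#Z(k_m)$, with $Z$ of finite type over $k$.
Each term contributes to the series the zeta function of $Z$ at $q^it$, or its inverse.
\end{proof}

\subsection{Meromorphic continuation}

\begin{proof}[Proof of Theorem~\ref{thm:mero}]
The product of traces is a Hecke function $h$. Let $\ep$ be as in the proof of Proposition~\ref{p:approx}. By Proposition~\ref{p:mass},
\[
f(m):=\sum_{\s\in\Loc_m(D)}\frac{h(\s)}{J(\s)}=Q^\kappa\vol(K)\int\ep\,\frac{hL^*Z}{J}\,d\mu_m .
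\]
The integrand is approximable by Proposition~\ref{p:approx}. Replace it by an element of $\cH$ and apply Proposition~\ref{p:count}.
For every $N$, we obtain finitely many numbers $\alpha_i$ with
\[
f(m)=\sum_i\pm\alpha_i^m+O(q^{-mN}).
\]
So the series in the theorem is $\prod_i(1-\alpha_it)^{\pm1}$ times a nowhere vanishing holomorphic function on the disk $|t|<q^N$.
\end{proof}

\subsection{Multiplication kernels}

\begin{proof}[Proof of Theorem~\ref{thm:alg}(1)]
If all the sets $\Loc_m(R)$ are empty, take $A=0$. Otherwise, choose an Artin--Schreier sheaf on $X\setminus S$ whose Swan conductor
at each $s$ exceeds all the slopes of $R_s$. Tensoring with it preserves genericity. It also respects both group actions,
provided that $\EE$ contains its traces. So we may assume that no $R_s$ has nonzero invariants under wild inertia.

All members of all the sets $\Loc_m(R)$ then have the same conductor $D$, whose support is $S$.
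Take $U=X\setminus S$, so that $Z(\s)=1$ for these members. By genericity, the support of $\ep_R$ consists exactly of the orbits indexed by
$\Loc_m(R)\subset\Loc_m(D)$.

For a function $f$ on $\Loc_m(R)$, put
\[
\lambda(f)=\sum_{\s\in\Loc_m(R)}\frac{f(\s)}{L^*(\s)}.
\]
If $f_z$ is a Hecke family, then Proposition~\ref{p:mass} gives
\[
\lambda(f_z)=Q^\kappa\vol(K)\langle\ep_Rf_z\Wh,\Wh\rangle .
\]
By Propositions~\ref{p:exact} and \ref{p:count}, this is an $\EE$-valued trace function of $z$ divided by a product of factors $Q^i-1$.

Take $Y$, $h$ and $h'$ from Lemma~\ref{l:diag}. Define linear maps
\begin{align*}
\pi&:\CC^{Y(k_m)}\to\CC^{\Loc_m(R)},&\pi(1_y)&=h_y,\\
\iota&:\CC^{\Loc_m(R)}\to\CC^{Y(k_m)},&\iota(f)(y)&=\lambda(fh'_y).
\end{align*}
That lemma says that $\pi\iota$ is the identity. Use $\iota$ and $\pi$ to transport the pointwise algebra structure of $\CC^{\Loc_m(R)}$.
The idempotent $\iota\pi$, the product and the unit then have the matrices
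\begin{equation}\label{eq:kernel}
e(y,y')=\lambda(h_yh'_{y'}),\qquad \mathrm{mult}(y,y',y'')=\lambda(h_yh_{y'}h'_{y''}),\qquad \mathbf 1(y)=\lambda(h'_y).
\end{equation}
By the previous paragraph, these are morphisms in $\cC_\EE$. Morphisms in this category are functions, so identities between them can be checked
separately for each $m$. Thus $A=(Y,e)$ is a commutative associative unital algebra, and
$\phi_m(A)\otimes_\EE\CC\simeq\CC^{\Loc_m(R)}$. In particular, $\phi_m(A)$ is semisimple.

The character attached to $\s$ sends the image of $1_y$ to $h_y(\s)$. The family $h$ is defined over $k$, so this identification commutes with $\ZZ/m$.
For $\alpha\in\Aut(\CC/\EE)$, let $\s^\alpha$ be the parameter of the conjugate cusp form. It has the same conductor as $\s$.
The operators $\ep_R$ and $h_y$ have coefficients in $\EE$. Hence $\ep_R(\s^\alpha)=1$ and $h_y(\s^\alpha)=\alpha(h_y(\s))$.
This is the equivariance for $\Aut(\CC/\EE)$.
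\end{proof}

\begin{remark}
Any Hecke family $f$ on a scheme $Y'$ defines a morphism $Y'\to A$, with matrix $\lambda(f_{y'}h'_y)$.
So $A$ records the Hecke eigenvalues as well as the sets $\Loc_m(R)$.
Under $f\mapsto f\ep_R\Wh$, its unit corresponds to the Whittaker function, as the structure sheaf does in \cite{NY}.
\end{remark}

\subsection{Denominators}

\begin{proof}[Proof of Theorem~\ref{thm:alg}(2)]
Here $\Loc_m(D)$ is the set of triples of nontrivial characters of $k_m^\times$ with trivial product.
The generator $\Fr_3$ of $\ZZ/m$ acts by cubing, up to the convention for its direction, which plays no role for $m=2$.
The set $\Loc_1(D)$ is empty. The set $\Loc_2(D)$ contains $(\chi,\chi,\chi^2)$, where $\chi$ has order $4$.

Suppose that $A=(Y,e)$ exists. The image $\Lambda$ of $\ZZ[1/3]^{Y(k_2)}$ under $e$ is a subring of $\phi_2(A)$, finite over $\ZZ[1/3]$.
Since $\phi_1(A)$ has no characters, it is zero. So the counting function $\mathbf 1$ vanishes for $m=1$.

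At a point of $Y(k)$, the values of any counting function for $m=1$ and $m=2$ are congruent modulo $2$.
Hence for $m=2$, the function $\mathbf 1$ is $\Fr_3$-invariant and takes even values on the fixed points of $\Fr_3$.
It is therefore of the form $v+\Fr_3v$ with $v\in\ZZ[1/3]^{Y(k_2)}$. Applying $e$ gives $1=a+\Fr_3a$ with $a\in\Lambda$.

By equivariance, the character of $\phi_2(A)$ attached to $(\chi,\chi,\chi^2)$ takes values in $\QQ(\sqrt{-1})$,
and it carries $\Fr_3$ to complex conjugation. By integrality, it maps $a$ into $\ZZ[1/3][\sqrt{-1}]$.
Every element of this ring has even trace, so $1=a+\ov a$ is impossible.
\end{proof}

\end{document}
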